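\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\Part}[2]{\bigskip\begin{center}\Large\bfseries #1\\[1mm]#2\end{center}}
\title{\bf Multiplicity one in all characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider the restriction of irreducible representations from $GL(n+1)$ to $GL(n)$, and its analogues for unitary and orthogonal groups. The base field is any non archimedean local field, and the coefficient field is algebraically closed of characteristic different from the residual one. We prove that multiplicity at most one holds if and only if $q^j\neq1$ in the coefficient field for $1\le j\le m$, where $m$ is $n$ in the linear case and the Witt index of the smaller space otherwise. For complex representations this settles the unitary and orthogonal groups in characteristic $2$.
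\end{abstract}

\section*{Introduction}

Let $F$ be a non archimedean local field, of any characteristic, with residual characteristic $p$. Let $R$ be an algebraically closed field of characteristic $\ell\ne p$, possibly $0$. Representations are smooth and, like functions and distributions, have coefficients in $R$. Let $D$ be $F$ or a separable quadratic extension of $F$, and let $q$ be the cardinality of the residue field of $D$. We study the following pairs $G\subset M$, attached to a $D$-vector space $W$ and a hyperplane $V$.

\begin{itemize}
\item[(L)] $D=F$, $W=V\oplus Fe$, $M=GL(W)$ and $G=GL(V)$.
\item[(U)] $D\neq F$, $W$ is a non degenerate hermitian space, $\langle e,e\rangle\ne0$ and $V=e^\perp$. The group $M$ is the unitary group of $W$ and $G$ is the stabilizer of $e$.
\item[(O)] $D=F$, $W$ carries a quadratic form $Q$ with non degenerate polar form, $Q(e)\neq0$ and $V=e^\perp$. The group $M$ is $O(W)$ and $G$ is the stabilizer of $e$.
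\item[(O$'$)] $D=F$ has characteristic $2$ and $W=V\perp Fe$ is a quadratic space, with $Q(e)\ne0$ and with a polar form non degenerate on $V$. Here $M=O(W)$ and $G=O(V)$.
\end{itemize}
In characteristic $2$ the dimension of $W$ is even in case (O), where $G\simeq O(V)\times\mathbb Z/2$, and odd in case (O$'$).

Put $m=\dim V$ in case (L). In the other cases let $m$ be the largest dimension of a subspace of $V$ on which the hermitian or quadratic form vanishes. Our hypothesis is
\[
(H_m)\qquad\qquad q^j\neq 1\ \text{ in } R\quad\text{for } 1\le j\le m .
\]
It always holds if $\ell=0$. In case (L) it means that $\ell$ does not divide the order of $GL_m(\mathbb F_q)$.

\begin{theorem}\label{T1}
Assume $(H_m)$. For all irreducible representations $\pi$ of $M$ and $\rho$ of $G$,
\[\dim\Hom_G(\pi,\rho)\le 1 .\]
\end{theorem}

Define an anti-involution $\sigma$ of $M$, preserving $G$, as follows. In case (L) it is the transposition, for a basis of $V$ completed by $e$. In the other cases $\sigma(x)=\delta x^{-1}\delta$. Here $\delta=1$ if $D=F$, and otherwise $\delta$ conjugates the coordinates in an orthogonal basis containing $e$. Theorem \ref{T1} follows from:

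\begin{theorem}\label{T2}
Assume $(H_m)$. Then $\sigma$ fixes every distribution on $M$ which is invariant under conjugation by $G$.
\end{theorem}

The hypothesis cannot be weakened for any of the pairs.

\begin{theorem}\label{T3}
If $(H_m)$ fails, there are irreducible representations $\pi$ of $M$ and $\rho$ of $G$ with $\dim\Hom_G(\pi,\rho)\ge2$. The conclusion of Theorem \ref{T2} then fails as well.
\end{theorem}

For $R=\mathbb C$ and $F$ of characteristic $0$, Theorems \ref{T1} and \ref{T2} are the conjectures of Rallis and Schiffmann \cite{RS}. They proved case (L) for $\dim V\le8$ and reduced the other cases to the linear one. The conjectures were then proved by Aizenbud, Gourevitch, Rallis and Schiffmann \cite{AGRS}. Waldspurger \cite{Wa} treated special orthogonal groups, and Sun and Zhu \cite{SZ} the archimedean fields. In positive characteristic, still with $R=\mathbb C$, Theorem \ref{T1} for (L) is due to Aizenbud, Avni and Gourevitch \cite{AAG}. Mezer \cite{M1,M2} proved both theorems in odd characteristic. To our knowledge the unitary and orthogonal groups in characteristic $2$ had remained open.

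Much less was known for $\ell>0$. In case (L), with $\rho$ trivial, S\'echerre and Venketasubramanian \cite{SV} classified the distinguished representations when $q\neq1$ in $R$, and found multiplicity two when $q=1$ in $R$. Zhang \cite{Z} studied modular Gelfand pairs of finite and compact groups. We do not treat special orthogonal groups or the case $\ell=p$, and we do not determine the largest multiplicity when $(H_m)$ fails.

After a preliminary section the paper has three parts. Part I deals with $GL(n)$. It follows \cite{AGRS} and \cite{M1}, in a form which is insensitive to the characteristic of $F$ and isolates the one use of $(H_m)$. Part II deals with unitary and orthogonal groups. As in \cite[Part II]{RS} we stratify by the cyclic subspace of a vector, but we work on the group itself and replace the transversal slices by an auxiliary vector. No Cayley transform, Jordan decomposition or classification of conjugacy classes is needed there, and this is what allows characteristic $2$. Part III proves Theorem \ref{T3}. The Appendix contains the descent lemmas and defines the words \emph{symmetric} and \emph{skew}.

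\section{Theorem 2 implies Theorem 1}\label{S1}

This is the criterion of Gelfand and Kazhdan, as in \cite[\S2]{RS}. We check it over $R$, using only the conclusion of Theorem \ref{T2}. Irreducible representations of $M$ and $G$ are admissible and satisfy Schur's lemma, and their characters are linearly independent \cite[I.6, II.2.8]{V}.

Put $\iota(x)=\sigma(x)^{-1}$. The character of $\pi$ is fixed by $\sigma$, so $\pi\circ\iota\simeq\pi^\vee$. As $G$ is closed in $M$, the same holds for $\rho$. Let $\Pi=\pi\otimes\rho^\vee$, a representation of $M\times G$. The linear forms on $\Pi$ invariant under the diagonal copy of $G$ make up $\Hom_G(\pi,\rho)$. Suppose that $L\ne0$ is such a form. Since $\Pi\circ\iota\simeq\Pi^\vee$, there is also an invariant form $L'\neq0$ on $\Pi^\vee$.

For $f\in\cS(M\times G)$ put $L_f=L\circ\Pi(f)\in\Pi^\vee$ and $L'_f=L'\circ\Pi^\vee(f)\in\Pi$. The distribution $\Theta(f)=L'(L_f)$ is biinvariant under $G$. In the coordinates $(xg^{-1},g)$ of $(x,g)$ it is therefore $\xi\otimes dg$, with $\xi$ invariant under conjugation by $G$. Hence $\Theta$ is fixed by $\sigma$. With $\check f(x)=f(x^{-1})$ we have
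\[\Theta(f_1*f_2)=\langle L_{f_1},L'_{\check f_2}\rangle .\]
The left kernel of this pairing is $\{f: L_f=0\}$, the right kernel depends only on $L'$, and $\sigma$ exchanges the two. Thus $L'$ determines the kernel of $f\mapsto L_f$. By Schur's lemma it determines $L$ up to a scalar. \qed

\Part{Part I}{General Linear Group}

Let $V=F^n$, $G=GL(V)$ and $\cX(V)=\End(V)\times V\times V^*$, with columns for $V$ and rows for $V^*$. Put
\[g(X,v,\varphi)=(gXg^{-1},gv,\varphi g^{-1}),\qquad \sigma(X,v,\varphi)=({}^tX,{}^t\varphi,{}^tv),\]
and let $\widetilde G=G\rtimes\{1,\sigma\}$.

\begin{theorem}\label{T4}
Under $(H_n)$ the space $\cX(V)$ is symmetric.
\end{theorem}

This gives case (L) of Theorem \ref{T2}. Indeed $\End(W)=\cX(V)\times F$ is then symmetric, and $M$ is a union of fibres of the invariant function $\det$, so Lemma \ref{A1} applies.

We argue by induction on $n$, the case $n=0$ being trivial. For $n\geq1$ the hypothesis forces $\ell\neq2$. By localization we may fix the characteristic polynomial $\chi$ of $X$. Let $\cX_\chi$ be the corresponding fibre and $\mathcal K$ the space of skew distributions on it. We must prove that $\mathcal K=0$.

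\section{Reduction to the singular set}

\begin{lemma}\label{L21}
The elements of $\mathcal K$ are supported on
$\Gamma=\{(X,v,\varphi):\varphi X^iv=0\text{ for all } i\ge0\}$.
\end{lemma}

\begin{proof}
For $c\ne0$ the group $G$ is transitive on the pairs $(v,\varphi)$ with $\varphi v=c$. The stabilizer of a standard pair is $GL_{n-1}(F)$, and $c^{-1}\sigma$ fixes this pair and transposes $X$. The fibre $\End(F^n)=\cX(F^{n-1})\times F$ is symmetric by induction. By Lemmas \ref{A1} and \ref{A2} the open set $\varphi v\neq0$ is symmetric. So the elements of $\mathcal K$ are supported on $\varphi v=0$.

Choose $s\in F$ with $\chi(s)\ne0$, and consider the homeomorphisms
\[A(X,v,\varphi)=(X,(X-s)v,\varphi),\qquad \tw(X,v,\varphi)=(X,(X-s)v,\varphi(X-s)^{-1})\]
of $\cX_\chi$. The first commutes with $G$, the second fixes invariant distributions by Lemma \ref{A3}, and $A=\sigma A\sigma\circ\tw$. Hence $A$ commutes with $\sigma$ on invariant distributions and preserves $\mathcal K$. It follows that $\varphi(X-s)^iv$ vanishes on the supports for every $i\geq0$.
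\end{proof}

\section{The cyclic case}

Fix a non trivial smooth character $\psi:F\to R^\times$. Let $A=F[t]/(f^k)$, with $f$ irreducible and $k\deg f\le n$. Choose a linear form $\lambda$ on $A$ such that $\lambda(xy)$ is a non degenerate pairing. The Fourier transform on $A^2$ is defined by the kernel $\psi(\lambda(xy'+x'y))$.

\begin{lemma}\label{L31}
Let $\eta$ be a distribution on $A^2$, invariant under $(x,y)\mapsto(ax,a^{-1}y)$ for $a\in F^\times$. If $\eta$ and $\widehat\eta$ are supported on $xy=0$, then $\eta$ is invariant under $(x,y)\mapsto(y,x)$.
\end{lemma}

\begin{proof}
Put $\mathcal Fh(x,y)=\int h(x,z)\psi(\lambda(zy))\,dz$ and define $S$ by $S(\mathcal Fh)=\eta(h)$. For $a\in A$, multiplication by $\psi(\lambda(axy))$ fixes $\eta$. So $S$ is invariant under $(x,y)\mapsto(x,y+ax)$. Up to a non zero constant, $\mathcal F\widehat h(x,y)=\mathcal Fh(-y,x)$. The hypothesis on $\widehat\eta$ therefore gives invariance under $(x,y)\mapsto(x+ay,y)$. As $A$ is a local ring, $S$ is invariant under $SL_2(A)$. For a uniformizer $\varpi$ of $F$, the invariance of $\eta$ gives
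\begin{equation}\label{E1}
S\bigl(h(\varpi\,\cdot)\bigr)=q^{k\deg f}S(h).
\end{equation}

For $0\le j\le k$ let $\mu_j$ be a Haar measure on $(f^jA)^2$. It is invariant under $SL_2(A)$, and
\begin{equation}\label{E2}
\mu_j\bigl(h(\varpi\,\cdot)\bigr)=q^{2(k-j)\deg f}\mu_j(h).
\end{equation}
The orbits of $SL_2(A)$ are $O_j=(f^jA)^2\setminus(f^{j+1}A)^2$ for $j<k$, and $O_k=\{0\}$. Suppose that $S$ is supported on $(f^jA)^2$. Its restriction to $O_j$ is then $c\mu_j$ for some $c\in R$. If $k\ne2j$, then $q^{(k-2j)\deg f}\ne1$ by $(H_n)$, so \eqref{E1} and \eqref{E2} give $c=0$. If $k=2j$, then $S-c\mu_j$ has the same two invariance properties as $S$ and vanishes on $O_j$.

Taking $j=0,\dots,k$ in turn, we find that $S=0$ if $k$ is odd, and that $S$ is a multiple of $\mu_{k/2}$ if $k$ is even. In the latter case $f^{k/2}A$ is its own orthogonal, so $\eta$ is also a multiple of $\mu_{k/2}$.
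\end{proof}

\section{Analysis on a conjugacy class}

Suppose $\mathcal K\neq0$. Let $\Sigma$ be the union of the conjugacy classes which contain the first component of a point in the support of some element of $\mathcal K$. The functions $X\mapsto\operatorname{rank}f(X)^j$, for the irreducible factors $f$ of $\chi$ and $j\le n$, are lower semicontinuous and determine the class of $X$. Choose a class $O\subset\Sigma$ where their sum is maximal. It is locally closed, and open in $\Sigma$. The next lemma uses the deformation introduced in \cite{AGRS}.

\begin{lemma}\label{L41}
Let $(X,v,\varphi)$ lie in the support of an element of $\mathcal K$, with $X\in O$. Then $\varphi Zv=0$ for every $Z$ commuting with $X$.
\end{lemma}

\begin{proof}
For $\mu\in F$ we have $\det(t-X-\mu v\varphi)=\chi(t)\bigl(1-\mu\varphi(t-X)^{-1}v\bigr)$. So replacing $X$ by $X+\mu v\varphi$ defines a homeomorphism of $\Gamma\cap\cX_\chi$. It commutes with $\widetilde G$, hence preserves $\mathcal K$ by Lemma \ref{L21}. At our point we get $X+\mu v\varphi\in\Sigma$ for all $\mu$, and so $X+\mu v\varphi\in O$ for small $\mu$.

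The linear map $Y\mapsto(X+\mu v\varphi)Y-YX$ thus has the same rank at $\mu=0$ as over the field $F(\mu)$. Its cokernel over $F[[\mu]]$ is therefore free, and its kernel contains an element $1+\mu Y_1+\cdots$. This gives $v\varphi=Y_1X-XY_1$, whence $\varphi Zv=\operatorname{trace}(Zv\varphi)=0$.
\end{proof}

Choose $\xi\in\mathcal K$ whose restriction to $O\times V\times V^*$ is not zero, and fix $X\in O$. The centralizer of $X$ is unimodular, because $O$ carries an invariant symplectic form. By Lemma \ref{A2} we obtain a non zero distribution $\eta$ on $V\oplus V^*$ which is skew for the stabilizer of $X$ in $\widetilde G$. The Fourier transform in $(v,\varphi)$ preserves $\mathcal K$ and commutes with this descent. So the condition of Lemma \ref{L41} holds on the supports of both $\eta$ and $\widehat\eta$.

Write the $F[t]$-module $V$ as a sum of modules $A_i=F[t]/(f_i^{k_i})$, and identify $A_i$ with its dual by a pairing $\lambda_i(xy)$. Then $V\oplus V^*=\bigoplus A_i^2$. Since $X$ is self-adjoint, the exchange of all the $x_i$ with the $y_i$ is given by an element of $\widetilde G\setminus G$ which fixes $X$. It multiplies $\eta$ by $-1$.

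On the other hand, take for $Z$ an element of $A_i$, acting by zero on the other summands. We find that $x_iy_i=0$ on the supports of $\eta$ and $\widehat\eta$. After fixing test functions on the other summands, Lemma \ref{L31} applies to $A_i^2$. So each exchange $x_i\leftrightarrow y_i$ fixes $\eta$. This contradiction proves Theorem \ref{T4}.

\Part{Part II}{Orthogonal and Unitary Groups}

In this part $V$ denotes a hermitian or quadratic space over $D$ whose form $\langle\cdot,\cdot\rangle$ is non degenerate and linear in the first variable. In the hermitian case we put $Q(x)=\langle x,x\rangle$. In the quadratic case $\langle\cdot,\cdot\rangle$ is the polar form of $Q$. If $\Tr$ is the trace of $D/F$ (the identity when $D=F$), then in both cases
\[Q(x+y)=Q(x)+Q(y)+\Tr\langle x,y\rangle .\]
Witt's extension theorem holds for these spaces in every characteristic \cite[\S4, no.~3]{Bo}.

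Let $G=G(V)$ be the group of isometries. An \emph{anti-isometry} is a conjugate-linear bijection $\gamma$ preserving $Q$; it satisfies $\langle\gamma x,\gamma y\rangle=\langle y,x\rangle$. Involutive anti-isometries exist: take the identity if $D=F$, and conjugation in an orthogonal basis otherwise. Let $\widetilde G$ consist of the pairs $(\gamma,1)$ with $\gamma\in G$ and $(\gamma,-1)$ with $\gamma$ an anti-isometry. It acts on $G\times V$ by
\[(\gamma,\epsilon)(g,v)=(\gamma g^\epsilon\gamma^{-1},\gamma v).\]
By Lemma \ref{A3}, the map $\tw(g,v)=(g,gv)$ fixes the invariant distributions on any locally closed $G$-stable subset.

For $c\in Q(V)$ put $S_c=\{v:Q(v)=c\}$. Let $m(V,c)$ be the largest dimension of a subspace on which $Q$ vanishes and which is orthogonal to some vector of $S_c$. It is at most the Witt index $m(V)=m(V,0)$.

\begin{theorem}\label{T5}
Under $(H_{m(V,c)})$ the space $G\times S_c$ is symmetric.
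\end{theorem}

Call $V$ \emph{good} if $G\times V$ is symmetric. By localization, Theorem \ref{T5} shows that $V$ is good under $(H_{m(V)})$. We prove the theorem by induction on $\dim V$, the case $V=0$ being trivial. As $m(V_0)\le m(V,c)$ for any subspace $V_0$ orthogonal to a vector of $S_c$, we may assume:
\begin{equation}\label{E3}
\text{\emph{every proper non degenerate subspace orthogonal to a vector of $S_c$ is good.}}
\end{equation}

\section{Isometries prescribed on a hyperplane}

In this section $V=T\perp V_0$, where $V_0$ is good, and $T_0$ is a hyperplane of $T$. We put $G_0=G(V_0)$. We fix an involutive anti-isometry $\delta$ of $V$ preserving $T$, and write $\sigma(g)=\delta g^{-1}\delta$.

\begin{lemma}\label{L51}
Let $H$ be the subgroup of $G$ fixing $T_0$ pointwise, and suppose $\delta T_0=T_0$. Then $\sigma$ fixes every distribution on $H$ invariant under conjugation by $G_0$.
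\end{lemma}

\begin{proof}
Let $e$ span the orthogonal of $T_0$ in $T$. Then $\delta e=\kappa e$ with $\kappa\bar\kappa=1$. Replacing $\delta$ by $\bar\kappa\delta$ does not change $\sigma$, so we may assume $\delta e=e$. Choose $f\in T$ with $\langle f,e\rangle=1$. For $h\in H$ the image of $h-1$ is orthogonal to $T_0$. Thus $hf=f+u-ae$ with $u\in V_0$ and $a\in D$, and $Q(hf)=Q(f)$ means that
\begin{equation}\label{E4}
Q(u)=\Tr a-a\bar a\,Q(e).
\end{equation}
Fix $b\in D$ with $\Tr b=Q(e)$. For $(u,a)$ satisfying \eqref{E4}, define
\begin{align*}
s(u,a)x&=x-\bar a^{-1}\langle x,z\rangle z,\quad\text{where } z=u-ae, &&\text{if }a\ne0,\\
s(u,0)x&=x+\langle x,e\rangle u-\langle x,u\rangle e-b\langle x,u\rangle u .
\end{align*}
These maps preserve $Q$, because $Q(z)=\Tr a$ in the first case and $Q(u)=0$ in the second. They fix $T_0$ and send $f$ to $f+u-ae$. Hence every $h\in H$ is uniquely of the form $s(u,a)h_0$ with $h_0\in G_0$. For fixed $a$, this identifies the corresponding closed subset of $H$ with the closed subset of $G_0\times V_0$ defined by \eqref{E4}. The identification commutes with $G_0$.

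The inverse of an isometry is its adjoint. Computing it we find
\[\sigma(s(u,a))=s(\varepsilon_a\delta u,a),\qquad \varepsilon_a=a/\bar a\ \ (a\ne0),\quad\varepsilon_0=-1 .\]
Therefore $\sigma$ preserves $a$ and acts on the fibre by
\[(h_0,u)\longmapsto(\delta h_0^{-1}\delta,\ \varepsilon_a\delta h_0^{-1}u).\]
This is $\tw^{-1}$ followed by the element $(\varepsilon_a\delta,-1)$ of $\widetilde G_0$. As $V_0$ is good, it fixes the invariant distributions on the fibre. We conclude by localization with respect to $a$.
\end{proof}

\begin{lemma}\label{L52}
Let $\phi:T_0\to T$ be an isometric embedding such that $\delta\phi$ is an involution of $T_0$. Then $Z=\{g\in G: g_{|T_0}=\phi\}$ is stable under $\sigma$, and $\sigma$ fixes every $G_0$-invariant distribution on $Z$.
\end{lemma}

\begin{proof}
Extend $\phi$ to an isometry of $T$ by Witt's theorem, and by the identity on $V_0$. The anti-isometry $\delta'=\delta\phi$ is involutive on $T_0$ and on $V_0$. The bilinear form $B(x,y)=\langle x,\delta'y\rangle$ on $T$ satisfies $B(y,x)=B(\delta'^2x,y)$. So $B(x,y)=B(y,x)$ whenever $x\in T_0$. Since $T_0$ is a hyperplane, $B$ is symmetric, and thus $\delta'^2=1$. Now $Z=\phi H$ and $\sigma(\phi h)=\phi\,\delta'h^{-1}\delta'$. Apply Lemma \ref{L51} to $\delta'$.
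\end{proof}

\section{A Frobenius type descent}

Let $\cA=D[t,t^{-1}]$ and let $a\mapsto a^*$ be its conjugate-linear involution with $t^*=t^{-1}$. For $g\in G$ the adjoint of $a(g)$ is $a^*(g)$. Expanding $Q(\sum a_ig^iv)$ also gives
\begin{equation}\label{E5}
Q(a^*(g)v)=Q(a(g)v).
\end{equation}
A monic polynomial $P$ with $P(0)\ne0$ is \emph{self-dual} if the ideal $(P)$ of $\cA$ is stable under $*$. Fix such a $P$ (possibly $P=1$), an integer $k\ge1$, an element $\beta=\alpha t^j$ with $\alpha\bar\alpha=1$, and a linear form $\lambda$ on $\cA/P$ such that
\begin{equation}\label{E6}
\lambda(\beta a^*)=\overline{\lambda(a)} .
\end{equation}
Let $\cA_k$ be the span of $1,\dots,t^{k-1}$, and put $\mathbb T=\cA/P\oplus\cA_k$. Let $Y$ be the space of triples $(g,v,w)\in G\times V\times V$ such that
\[P(g)v=0,\qquad\langle a(g)v,w\rangle=\lambda(a)\quad(a\in\cA),\]
and such that the map
\[\theta:\mathbb T\to V,\qquad\theta(a,b)=a(g)v+b(g)w\]
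is injective with non degenerate image.

The conjugate-linear map $J(a,b)=(\beta t^{k-1}a^*,\,t^{k-1}b^*)$ is an involution of $\mathbb T$. We have
\[Q\theta(a,b)=Q(a(g)v)+Q(b(g)w)+\Tr\lambda(ab^*),\]
so $J$ preserves $Q\circ\theta$, by \eqref{E5} and \eqref{E6}. We let $G$ act on $Y$ in the obvious way, and the other elements of $\widetilde G$ by
\begin{equation}\label{E7}
(\gamma,-1)(g,v,w)=\bigl(\gamma g^{-1}\gamma^{-1},\ \gamma\beta(g)g^{k-1}v,\ \gamma g^{k-1}w\bigr).
\end{equation}
This replaces $\theta$ by $\gamma\theta J$. Hence \eqref{E7} defines an action of $\widetilde G$ on $Y$, and the form $Q\circ\theta$ is an invariant of this action.

\begin{proposition}\label{P61}
A fibre of the map $(g,v,w)\mapsto Q\circ\theta$ is symmetric if, at one of its points, the orthogonal of $\theta(\mathbb T)$ is good.
\end{proposition}

\begin{proof}
By Witt's theorem $G$ is transitive on the embeddings $\mathbb T\to V$ inducing the given form. Fix the embedding $\theta$ attached to the given point, and put $T=\theta(\mathbb T)$ and $V_0=T^\perp$. The stabilizer of $\theta$ in $\widetilde G$ is generated by $G(V_0)$ and $(\delta,-1)$, where $\delta$ is $\theta J\theta^{-1}$ on $T$ and any involutive anti-isometry on $V_0$.

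Let $T_0=\theta(\cA/P\oplus\cA_{k-1})$, and define $\phi$ on $T_0$ by $\phi\theta(a,b)=\theta(ta,tb)$. The triples above $\theta$ correspond exactly to the $g\in G$ with $g_{|T_0}=\phi$. The formula
\[\delta\phi\,\theta(a,b)=\theta(\beta t^{k-2}a^*,\,t^{k-2}b^*)\]
shows that $\delta\phi$ is an involution of $T_0$. Lemmas \ref{L52} and \ref{A2} give the result.
\end{proof}

The \emph{singular set} is now
\[\Gamma=\{(g,v)\in G\times S_c:\langle g^iv,v\rangle=0\text{ for all }i\in\mathbb Z\}.\]
For quadratic spaces in characteristic $2$ it can be non empty even if $c\ne0$.

\begin{proposition}\label{P62}
The complement of $\Gamma$ in $G\times S_c$ is symmetric.
\end{proposition}

\begin{proof}
Let $Y_k$ be the open set of $(g,w)\in G\times S_c$ where the Gram matrix of $w,\dots,g^{k-1}w$ is invertible. These sets cover the complement of $\Gamma$. Indeed, let $s\ge0$ be minimal with $\langle g^sw,w\rangle\ne0$. If $s=0$ take $k=1$. Otherwise take $k=2s$: the two diagonal blocks of size $s$ are zero, and the other two are triangular and invertible.

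The set $Y_k$ is a union of fibres as in Proposition \ref{P61}, with $P=1$. By \eqref{E3} and localization it is symmetric for the action \eqref{E7}. That action differs from the original one by $\tw^{k-1}$.
\end{proof}

\section{Harish-Chandra's descent}

The characteristic polynomial $\chi$ of $g$ is self-dual and invariant under $\widetilde G$. By localization it suffices to treat $G_\chi\times S_c$, where $G_\chi\subset G$ is the fibre above $\chi$. Put $\Gamma_\chi=\Gamma\cap(G_\chi\times S_c)$. As in \cite{M2}, we descend along the primary decomposition.

\begin{proposition}\label{P71}
If $\chi$ has an irreducible factor $f$ which is not self-dual, then $\Gamma_\chi$ is symmetric.
\end{proposition}

\begin{proof}
For $g\in G_\chi$ write $V=V'\oplus X\oplus X'$. Here $X$ and $X'$ are the primary components for $f$ and $f^*$, and $V'$ is the sum of the others. The form $\langle\cdot,\cdot\rangle$ vanishes on $X$ and on $X'$, and puts them in duality; $V'$ is orthogonal to both. The form $Q$ also vanishes on $X$ and $X'$. This needs an argument only for quadratic spaces in characteristic $2$. There $g-1$ is invertible on these subspaces, and $Q((g-1)x)=2Q(x)=0$.

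The pair $(X,X')$ depends continuously on $g$, and $(\gamma,-1)$ replaces it by $(\gamma X',\gamma X)$. By Witt's theorem $G$ is transitive on such pairs, with stabilizer $G(V')\times GL_D(X)$. Let $(g,v)\in\Gamma_\chi$ and write $v=v'+x+x'$. The vectors $x$ and $x'$ belong to $\cA v$, so $\langle x,x'\rangle=0$ and $Q(v')=c$. In particular
\[\dim X+m(V',c)\le m(V,c).\]
Identify $X'$ conjugate-linearly with $X^*$. The fibre above $(X,X')$ becomes a closed subset of
\[\bigl(G(V')\times\{v':Q(v')=c\}\bigr)\times\cX(X).\]
The anti-isometry which exchanges a basis of $X$ with the dual basis of $X'$ acts on $\cX(X)$ by transposition. The first factor is symmetric by induction, and the second by Theorem \ref{T4} over the field $D$. We conclude by Lemmas \ref{A1} and \ref{A2}.
\end{proof}

\section{The singular set}

Suppose now that all the irreducible factors of $\chi$ are self-dual. Then so is every monic divisor $P$ of $\chi$. The set $\Gamma_P$ of $(g,v)\in\Gamma$ for which $v$ has annihilator $(P)$ is locally closed and stable under $\widetilde G$.

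\begin{proposition}\label{P81}
If $r=\deg P\ge1$, then $\Gamma_P$ is symmetric.
\end{proposition}

\begin{proof}
Define $\lambda$ on $\cA/P$ by $\lambda(t^i)=0$ for $0\le i\le r-2$ and $\lambda(t^{r-1})=1$. The pairing $\lambda(ab)$ is non degenerate. The linear form $a\mapsto\overline{\lambda(t^{r-2}a^*)}$ vanishes on the same powers of $t$, so it equals $\alpha\lambda$ for some $\alpha\in D$. Applying this operation twice gives $\alpha\bar\alpha=1$. Hence \eqref{E6} holds with $\beta=\alpha t^{r-2}$. We take $k=r$ and introduce an auxiliary vector $w$:
\[\widehat\Gamma=\{(g,v,w):(g,v)\in\Gamma_P,\ \langle a(g)v,w\rangle=\lambda(a)\text{ for all }a\in\cA\}.\]
At a point of $\widehat\Gamma$ the Gram matrix of $v,\dots,g^{r-1}v,w,\dots,g^{r-1}w$ has the form
\[\begin{pmatrix}0&C\\ {}^t\overline C&*\end{pmatrix},\qquad C=\bigl(\lambda(t^{i-j})\bigr)_{0\le i,j<r},\]
and $C$ is invertible. So $\widehat\Gamma$ is a closed subset of $Y$, and a union of fibres of $Q\circ\theta$. By Proposition \ref{P61}, \eqref{E3} and localization, it is symmetric for the action \eqref{E7}.

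It remains to come back to $\Gamma_P$. Let $\Lambda$ be the dual of $\cA/P$. For $(g,v)\in\Gamma_P$, the map $V\to\Lambda$ sending $w$ to $a\mapsto\langle a(g)v,w\rangle$ is conjugate-linear and onto. Its fibre above $\lambda$ is the fibre of $\widehat\Gamma\to\Gamma_P$. Fix Haar measures on $V$ and $\Lambda$, and give this affine space the quotient measure.

Near a point of $\Gamma_P$ we can choose one subspace $U\subset V$ which is mapped bijectively onto $\Lambda$. Then $\widehat\Gamma$ is locally the product of $\Gamma_P$ and $V/U$, and the fibre measure is a locally constant power of $p$ times a fixed Haar measure. Integration along the fibres is therefore a surjection
\[I:\cS(\widehat\Gamma)\longrightarrow\cS(\Gamma_P).\]

The fibre measures are invariant under $G$. They are also invariant under \eqref{E7}. Indeed $w\mapsto\gamma g^{k-1}w$ preserves the Haar measure of $V$. It induces on $\Lambda$ the involution which sends $\mu$ to $a\mapsto\overline{\mu(\beta a^*)}$, and an involution has modulus $1$.

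Let $\xi$ be an invariant distribution on $\Gamma_P$. Then $\xi\circ I$ is invariant under $G$, hence under \eqref{E7}. As $I$ is onto, $\xi$ is invariant under
\[(g,v)\longmapsto(\gamma g^{-1}\gamma^{-1},\ \gamma\alpha g^{2r-3}v).\]
Up to a power of $\tw$, this is the action of $(\gamma\alpha,-1)\in\widetilde G$.
\end{proof}

We can now finish the proof of Theorem \ref{T5}. Suppose first that $\ell\ne2$. If $\chi$ has a factor which is not self-dual, then $G_\chi\times S_c$ is symmetric by Propositions \ref{P62} and \ref{P71} and Lemma \ref{A1}(ii). Otherwise we stratify $\Gamma_\chi$ by the sets $\Gamma_P$, in order of decreasing degree. Propositions \ref{P62} and \ref{P81} then show that $G_\chi\times(S_c\setminus\{0\})$ is symmetric. This settles the case $c\neq0$.

If $c=0$, the hypothesis holds for every other value of $c$ too, so $G_\chi\times(V\setminus\{0\})$ is symmetric by localization. Let $\xi$ be an invariant distribution on $G_\chi$. The restriction of $\xi\otimes dv$ to this set is invariant under $G$, hence under $\widetilde G$. So $\xi$ is invariant under $\widetilde G$. Thus $G_\chi\times\{0\}$ is symmetric, and so is $G_\chi\times S_0$.

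Finally, if $\ell=2$, then $p\neq2$ and the hypothesis means that $m(V,c)=0$. If $c\ne0$ the set $\Gamma$ is empty and Proposition \ref{P62} suffices. If $c=0$ then $V$ is anisotropic, $S_0=\{0\}$, and the argument with $\xi\otimes dv$ applies. \qed

\section{Theorem 5 implies Theorem 2}

We return to the notations of the Introduction. In cases (U) and (O) put $c=Q(e)$. By Witt's theorem $M$ is transitive on $S_c\subset W$, and $m(W,c)=m$. So $M\times S_c$ is symmetric by Theorem \ref{T5}. The stabilizer of $e$ is generated by the unimodular group $G$ and $(\delta,-1)$, and the fibre above $e$ is $M$. Lemma \ref{A2} gives Theorem \ref{T2}.

In case (O$'$) the space $V$ is good. Embed $Fe$ in a plane $T=Fe\oplus Ff$ with $\langle f,e\rangle=1$. Then $W$ is the orthogonal of $e$ in $T\perp V$. Apply Lemma \ref{L51} with $T_0=Fe$, $V_0=V$ and $\delta=1$. Every isometry of $W$ fixes $e$, so the restriction map $H\to O(W)$ is onto by Witt's theorem. Its kernel has order $2$, by \eqref{E4}. Summation over the fibres is then a surjection $\cS(H)\to\cS(M)$ commuting with $G$ and with inversion. This proves Theorem \ref{T2} in the last case.

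\Part{Part III}{Multiplicity two}

Suppose that the order $d$ of $q$ in $R^\times$ is at most $m$. We may assume $R=\overline{\mathbb F}_\ell$, since irreducible representations over this field are absolutely irreducible. We fix a square root of $q$ and use normalized induction. We shall need the following \emph{generic irreducibility theorem}.

\begin{quote}\itshape
Let $\tau$ be an irreducible $\overline{\mathbb F}_\ell$-representation of a Levi subgroup of a connected reductive group over $F$. The representation parabolically induced from $\tau\otimes\omega$ is irreducible for all $\omega$ in a dense Zariski open set of unramified characters.
\end{quote}
This is due to Dat \cite[Theorem 5.1]{D} for groups having a discrete cocompact subgroup, which covers characteristic $0$ and case (L). That assumption is removed by the second adjointness theorem of \cite{DHKM}.

\section{Two induced representations}

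Let $\varpi$ be a uniformizer of $D$ and $\nu=|\det|_D$. Inflate an irreducible cuspidal representation of $GL_d(\mathbb F_q)$ to $\varpi^{\mathbb Z}GL_d(\mathcal O_D)$, with $\varpi$ acting trivially. The compactly induced representation $\tau$ of $GL_d(D)$ is irreducible \cite[III.3]{V}. Since $q^d=1$, the character $\nu$ is trivial on the inducing subgroup, and so
\begin{equation}\label{E8}
\tau\otimes\nu\simeq\tau .
\end{equation}
For $z\in R^\times$ put $\tau_z=\tau\otimes z^{\operatorname{val}\det}$.

In case (L) write $V=X\oplus V_1$ with $\dim X=d$, and put $W_1=X'=V_1\oplus Fe$. In the other cases choose subspaces $X,X'\subset V$ of dimension $d$, in duality, on which $Q$ vanishes. Let $V_1$ and $W_1$ be the orthogonals of $X\oplus X'$ in $V$ and $W$. The stabilizers $P$ and $P^-$ of $X$ and $X'$ in $M$ are opposite parabolic subgroups. Call $N$ and $N^-$ their unipotent radicals and $GL(X)\times M_1$ their common Levi factor. Their intersections with $G$ have a Levi factor $GL(X)\times G_1$.

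We need irreducible representations $\pi_1$ of $M_1$ and $\rho_1$ of $G_1$, with a non zero $G_1$-map $j:\pi_1\to\rho_1$. We take the trivial representations, except in two orthogonal cases where the Levi factor has further unramified characters.
\begin{itemize}
\item If $W_1$ is a hyperbolic plane, then $G_1$ has order $2$. Let $\pi_1$ be induced from an unramified character $y$ of $SO(W_1)\simeq F^\times$, and let $\rho_1$ be trivial.
\item If $V_1$ is a hyperbolic plane, let $\rho_1$ be induced from an unramified character $y$ of $SO(V_1)$. Let $\pi_1$ be the unramified principal series of $M_1$ which maps onto $\rho_1$ by restriction of functions.
\end{itemize}
In both cases $\pi_1$ and $\rho_1$ are irreducible for all but finitely many $y$. Put
\[I^\pm_M=\operatorname{Ind}_{P^\pm}^M(\tau_z\otimes\pi_1),\qquad I^\pm_G=\operatorname{Ind}_{P^\pm\cap G}^G(\tau_z\nu^{1/2}\otimes\rho_1),\]
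where $P^+=P$.

\begin{lemma}\label{L101}
For a suitable $y$ and all but finitely many $z$, these four representations are irreducible, and there are isomorphisms $J_M:I_M^+\to I_M^-$ and $J_G:I_G^+\to I_G^-$. Moreover $J_Mf(1)=\int_{N^-}f(n)\,dn$ for $f$ supported in $PN^-$.
\end{lemma}

\begin{proof}
We treat $M$; the proof for $G$ is the same. Let $a\in GL(X)$ be the scalar $\varpi$. The geometric lemma \cite[Theorem 5.2]{BZ}, \cite[II.2]{V} filters the Jacquet modules of $I_M^+$ with respect to $P$ and $P^-$ by double cosets. The cosets $P$ and $PP^-$ respectively contribute $\tau_z\otimes\pi_1$, on which $a$ acts by $z^d$.

Any other double coset is represented by an $a$-stable conjugate $X_1\ne X$ of $X$. On its contribution, $a$ is annihilated by a polynomial with roots $c_iz^s$. Here the $c_i$ do not depend on $z$, and $s=\operatorname{val}\det(a_{|X_1})<d$. So, for fixed $y$ and all but finitely many $z$, the representation $\tau_z\otimes\pi_1$ is the full generalized eigenspace of $a$ for $z^d$ in both Jacquet modules. Frobenius reciprocity gives $\End_M(I_M^+)=R$, and a non zero map $J_M$ with the stated formula. In the same way $\End_M(I_M^-)=R$.

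Let $M^\circ$ be the group of points of the neutral component, which has index at most $2$. Either $I_M^\pm$ restricts to a representation of $M^\circ$ parabolically induced from an irreducible one, or it is induced from such a representation of $M^\circ$. As $z$ (and $y$, if present) varies, the inducing representation runs through all its unramified twists; in case (L) this is true up to characters of $M$. By generic irreducibility we can choose $y$, for $M$ and $G$ at once, so that this representation of $M^\circ$ is irreducible for all but finitely many $z$. In the first case $I_M^\pm$ is then irreducible. In the second case the representation of $M^\circ$ is not isomorphic to its conjugate, because $\End_M(I_M^\pm)=R$, and $I_M^\pm$ is again irreducible. Hence $J_M$ is an isomorphism.
\end{proof}

\section{Proof of Theorem 3}

Take $y$ and $z$ as in Lemma \ref{L101}, and put $\pi=I_M^+$ and $\rho=I_G^+$. As modules over $GL(X)$, the quotients $N/(N\cap G)$ and $N^-/(N^-\cap G)$ are $X$ and its (conjugate) dual. So the moduli of $P^\pm$ and $P^\pm\cap G$ differ by $\nu^{\pm1}$. Restriction of functions to $G$, followed by $j$, therefore gives non zero $G$-maps
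\[A^+:I^+_M\to I_G^+,\qquad A^-:I_M^-\to\operatorname{Ind}_{P^-\cap G}^G(\tau_z\nu^{-1/2}\otimes\rho_1)\simeq I_G^- ,\]
where the last isomorphism comes from \eqref{E8}. Thus $A^+$ and $B=J_G^{-1}A^-J_M$ belong to $\Hom_G(\pi,\rho)$.

The closed set $\{x\in M:x^{-1}X\subset V\}$ contains $PG$. It does not contain $N^-$, since for $0\ne v\in X$ the component of $nv$ in $W_1$ takes every value as $n$ runs through $N^-$. We can therefore choose $f\in I_M^+$, supported in $PN^-$ and outside this closed set, such that
\[(1\otimes j)\int_{N^-}f(n)\,dn\ne0 .\]
Then $A^+f=0$ and $Bf\ne0$. As $A^+\ne0$, the maps $A^+$ and $B$ are linearly independent. The second assertion of Theorem \ref{T3} follows from Section \ref{S1}. \qed

\Part{Appendix}{Descent with coefficients in $R$}
\renewcommand{\thesection}{A}
\setcounter{lemma}{0}

Our spaces are Hausdorff, locally compact, totally disconnected and countable at infinity. We write $\cS(Y)$ for the space of locally constant, compactly supported functions $Y\to R$; distributions are the linear forms on $\cS(Y)$. Our groups have open pro-$p$ subgroups. We normalize Haar measures so that the volumes of these subgroups are powers of $p$, and these measures then make sense over $R$. A homogeneous space $G/H$ carries at most one invariant distribution up to a scalar, since $\cS(G/H)$ is a quotient of $\cS(G)$.

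Let $G$ have index $2$ in a group $\widetilde G$ acting on $Y$, and let $\sigma\in\widetilde G\setminus G$. A $G$-invariant distribution $\xi$ is \emph{skew} if $\sigma\xi=-\xi$. We call $Y$ \emph{symmetric} if $\sigma$ fixes every $G$-invariant distribution. For $\ell\ne2$ this means that the only skew distribution is $0$. Subsets below are stable under $\widetilde G$.

\begin{lemma}\label{A1}
{\rm(i)} Closed subsets of symmetric spaces, and unions of open symmetric subsets, are symmetric.

{\rm(ii)} If $\ell\ne2$, and if an open subset of $Y$ and its complement are symmetric, then so is $Y$.

{\rm(iii)} If $Y_i$ is symmetric for $\widetilde G_i$ $(i=1,2)$, then every $G_1\times G_2$-invariant distribution on $Y_1\times Y_2$ is invariant under $\widetilde G_1\times\widetilde G_2$.

{\rm(iv) (Localization \cite{Be})} Let $Y\to Z$ be a continuous $\widetilde G$-invariant map. Then $Y$ is symmetric if and only if all the fibres are.
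\end{lemma}

\begin{proof}
Assertion (i) is clear. For (ii), a skew distribution vanishes on the open subset, hence is a skew distribution on the complement. For (iii), fix a test function in one of the variables.

For (iv), note that $Y$ is symmetric if and only if each $f-\sigma f$ is a finite sum of functions $gh-h$, with $g\in G$ and $h\in\cS(Y)$. If such an identity holds on one fibre, extend the functions $h$ to $Y$. The identity then holds above a compact open neighbourhood of the given point of $Z$. A finite partition of the image of the support of $f-\sigma f$ completes the proof.
\end{proof}

\begin{lemma}[Frobenius descent]\label{A2}
Let $Y\to Z$ be a continuous $\widetilde G$-map, with $G$ transitive on $Z$. Let $H\subset\widetilde H$ be the stabilizers of $z\in Z$, and suppose that $G$ and $H$ are unimodular. The formula
\[\xi(f)=\int_{G/H}\eta\bigl(y\mapsto f(gy)\bigr)\,dg\]
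defines a bijection from the $H$-invariant distributions $\eta$ on the fibre $Y_z$ onto the $G$-invariant distributions $\xi$ on $Y$. It is compatible with supports and with the action of $\widetilde H/H=\widetilde G/G$. In particular $Y$ is symmetric if and only if $Y_z$ is.
\end{lemma}

For complex coefficients see \cite{Be} or \cite[Appendix]{RS}. Over $R$, the module $\cS(Y)$ is compactly induced from $\cS(Y_z)$, and the bijection is the duality between compact and smooth induction \cite[I.5]{V}. The compatibilities are read off from the formula, the measure on $G/H$ being invariant under $\widetilde G$.

\begin{lemma}\label{A3}
Let $G$ be unimodular, and let $\gamma:Y\to G$ be continuous with $\gamma(gy)=g\gamma(y)g^{-1}$. Then the map $\tw(y)=\gamma(y)y$ fixes every $G$-invariant distribution $\xi$ on $Y$.
\end{lemma}

\begin{proof}
Consider the homeomorphisms $A(x,y)=(x,xy)$ and $B(x,y)=(x^{-1}\gamma(y),y)$ of $G\times Y$. The first preserves $dx\otimes\xi$ because $\xi$ is invariant, and the second because $G$ is unimodular. We have $BA(x,y)=(\gamma(y)x^{-1},xy)$, and therefore $(BA)^2(x,y)=(x,\tw(y))$.
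\end{proof}

\end{document}
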